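\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*),font=\normalfont}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\GFS}{G_{\mathrm{FS}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Half-space models with general weights]{Invariant measures for half-space polymers and LPP with general weights: classification and the one force--one solution principle}
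\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the extremal invariant measures of half-space directed polymers and last-passage percolation with general i.i.d.\ bulk and boundary weights. The bulk weights need more than two moments and, at zero temperature, unbounded support. There is one minimal measure, one further measure for each one-sided derivative of the full-space shape function above a threshold set by the boundary, and no other. We also classify the jointly invariant measures and prove an almost sure one force--one solution principle. Such a classification was previously known for geometric last-passage percolation, where Das, Sorensen and Yang obtained it from exact formulas. Specializing to inverse-gamma weights, we prove the conjecture of Barraquand and Corwin on the extremal invariant measures of the half-space log-gamma polymer and their domains of attraction. The proof uses no integrability and no regularity of the shape function. It rests on showing that an extremal invariant measure is determined by the rate at which the height grows at the boundary.
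\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Growth models with a boundary}
Planar directed polymers and last-passage percolation (LPP) are the basic lattice models of the KPZ universality class. When paths are confined to a half-space, the wall competes with the bulk disorder, and a sufficiently rewarding wall pins them. The wall also destroys spatial translation invariance. Invariant measures of the height profile are then usually not stationary in space, so they cannot be sorted by a spatial ergodic decomposition, as is done in full space.

\subsection{Invariant measures}
Barraquand and Corwin \cite{BC} found explicit families of invariant measures for the half-space log-gamma polymer and for half-space exponential and geometric LPP. For the polymer they conjectured that the family contains every extremal invariant measure and attracts every initial condition with an asymptotic slope \cite[Conjecture 1.9]{BC}. Das and Serio \cite{DS} proved convergence to stationarity for the polymer started from a point, and Dauvergne and Zhang \cite{DZ} constructed jointly invariant measures for the solvable models.

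The closest work to ours is that of Das, Sorensen and Yang \cite[Theorems 1.10, 1.12, 1.17]{DSY}. For geometric LPP they classified the invariant and jointly invariant measures and proved a one force--one solution principle, with convergence in probability in the phase of the minimal measure. To our knowledge this is the only classification known for a half-space model of this type. Its proof needs the explicit measures, tail bounds from exact formulas, and the Pfaffian Schur line ensemble. Here we remove solvability altogether and treat positive and zero temperature at once.

\subsection{Preliminaries and definitions}
For $a,b\in[-\infty,\infty)$ put
\[
a\oplus b=\log(e^a+e^b)\quad\text{at \textbf{positive temperature}},\qquad a\oplus b=\max(a,b)\quad\text{at \textbf{zero temperature}}.
\]
Any finite inverse temperature can be absorbed into the weights. Let $e_1,e_2$ be the unit vectors, $d_n=(n,n)$, $\HH_k=\{(i,j)\in\Z^2:i-j\ge k\}$ and $\HH=\HH_0$. Row $n$ consists of the sites with second coordinate $n$, and $\N=\{1,2,\dots\}$.

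Let $(\omega_x)_{x\in\Z^2}$ and $(\eta_n)_{n\in\Z}$ be independent i.i.d.\ families of real random variables. The half-space weights are $w_x=\omega_x$ for $x\in\HH_1$ and $w_{d_n}=\eta_n$. The following is in force throughout.

\begin{assumption}\label{ass}
The variable $\omega_0$ is not constant, $\Ex|\omega_0|^p<\infty$ for some $p>2$, and $\Ex|\eta_0|<\infty$. At zero temperature, $\omega_0$ is also unbounded from above.
\end{assumption}

A \textbf{solution} is a function $h$ with
\begin{equation}\label{eq:rec}
h(x)=w_x+\bigl(h(x-e_1)\oplus h(x-e_2)\bigr)\quad(x\in\HH_1),\qquad h(d_n)=\eta_n+h(d_n-e_2).
\end{equation}
It is \textbf{eternal} if it is real-valued and \eqref{eq:rec} holds on all of $\HH$. Its \textbf{profile} on row $n$ is $(h(n+k,n)-h(n,n))_{k\in\N}$. For $f\in\R^\N$, let $h_{f,n}$ be the solution above row $n$ with initial values $h_{f,n}(n+k,n)=f(k)$, $k\in\N$.

\begin{definition}
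A probability measure $\nu$ on $\R^\N$ is \textbf{invariant} if, for $f\sim\nu$ independent of the weights, the profile of $h_{f,0}$ on row $1$ has law $\nu$. A probability measure on $(\R^\N)^m$ is \textbf{jointly invariant} if the same holds when $m$ initial conditions are evolved with common weights. \textbf{Extremal} means extreme in the convex set of such measures.
\end{definition}

For $x,y\in\HH$ let
\[
G(x,y)=\bigoplus_{\pi:x\to y}\ \sum_{z\in\pi\setminus\{x\}}w_z,
\]
where $\pi$ ranges over up-right paths in $\HH$ and an empty $\oplus$-sum is $-\infty$. Define $\GFS$ in the same way with paths in $\Z^2$ and weights $\omega$. The subadditive ergodic theorem gives deterministic limits
\[
v_*=\lim_{n\to\infty}\tfrac1nG(d_0,d_n),\qquad g(z)=\lim_{n\to\infty}\tfrac1n\GFS(0,\lfloor nz\rfloor),\quad z\in\R_{\ge0}^2,
\]
and $g(1,1)\le v_*<\infty$ (Lemma \ref{lem:convex}). The function $\rho(s)=g(s,1)$ is concave. Set
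\begin{equation}\label{eq:Theta}
\begin{gathered}
V(\theta)=\max_{0\le s\le1}\bigl[\rho(s)+(1-s)\theta\bigr],\qquad \theta_*=\max\{\theta:V(\theta)\le v_*\},\\
\Theta=\{\theta>\theta_*:\ \theta\text{ is a left or right derivative of $\rho$ at some }s\in(0,1)\}.
\end{gathered}
\end{equation}
The function $V$ is convex, nondecreasing, and strictly increasing on $[\theta_*,\infty)$, with $V(\theta_*)=v_*$. The boundary weights enter \eqref{eq:Theta} only through $v_*$.

\subsection{Classification of invariant measures}
Our first main result is the following.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, the following hold at either temperature.
\begin{enumerate}
\item For each $\theta\in\Theta$ there is exactly one invariant measure $\mu_\theta$ under which $f(k)/k\to\theta$ almost surely.
\item As $n\to\infty$, the profile of $G(d_0,\cdot)$ on row $n$ converges in law to an invariant measure $\mu_*$.
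\item The extremal invariant measures are exactly $\mu_*$ and $\mu_\theta$, $\theta\in\Theta$. They are distinct: $\int f(1)\,d\mu+\Ex\eta_0$ equals $v_*$ for $\mu=\mu_*$ and $V(\theta)$ for $\mu=\mu_\theta$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:class}. No moment or growth condition is placed on the invariant measures.

\begin{remark}\label{rmk:diff}
The set $\Theta$ is always unbounded, and $\Theta=(\theta_*,\infty)$ if $g$ is differentiable. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite[Theorem 2.1]{JRSdiff} have very recently proved differentiability for the i.i.d.\ corner growth model. Hence $\Theta=(\theta_*,\infty)$ at zero temperature for all weights covered by their theorem. We know of no analogue at positive temperature, and our general theorems do not use differentiability.
\end{remark}

\subsection{One force--one solution principle}
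Each extremal measure is carried by an eternal solution that is determined by the noise.

\begin{theorem}\label{thm:1F1S}
For each $\theta\in\Theta\cup\{*\}$ there is an eternal solution $W^\theta$ with $W^\theta(0)=0$ whose profile on row $n$ has law $\mu_\theta$ and is a shift-covariant function of the weights on rows $\le n$. It is attracting in the following sense.
\begin{enumerate}
\item Let $\theta\in\Theta$ be an accumulation point of $\Theta$ from both sides. With probability one, simultaneously for all $f$ with $f(k)/k\to\theta$,
\[
\lim_{N\to\infty}\bigl[h_{f,-N}(x)-h_{f,-N}(0)\bigr]=W^\theta(x)\qquad\text{for all }x\in\HH.
\]
\item Suppose $\inf\Theta=\theta_*$. With probability one, simultaneously for all $f$ with $\limsup_k f(k)/k\le\theta_*$, the same limit equals $W^*(x)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:1F1S} is proved in Section \ref{sec:1F1S}. The hypothesis in (i) fails for at most countably many $\theta\in\Theta$, and both hypotheses hold whenever $g$ is differentiable. The almost sure convergence in (ii) strengthens \cite{DSY} even for geometric weights. We also show that the backward geodesics, or polymer paths, of each $W^\theta$ coalesce (Proposition \ref{prop:coal}).

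\subsection{Jointly invariant measures}
The same solutions describe several initial conditions driven by one noise.

\begin{theorem}\label{thm:joint}
The extremal jointly invariant measures on $(\R^\N)^m$ are exactly the joint laws of the profiles of $W^{\theta_1},\dots,W^{\theta_m}$ on row $0$, for $\theta_1,\dots,\theta_m\in\Theta\cup\{*\}$.
\end{theorem}

Theorem \ref{thm:joint} is proved in Section \ref{sec:class}.

\subsection{The exactly solvable models}\label{sec:solvable}
Let $(P_a)_{a>0}$ be one of the following families, with mean $M(a)$, and let $P_0=\delta_\infty$.
\begin{itemize}
\item Log-gamma polymer (positive temperature): the law of $-\log\mathrm{Gamma}(a)$, with $M(a)=-\Gamma'(a)/\Gamma(a)$.
\item Exponential LPP (zero temperature): the exponential law of rate $a$, with $M(a)=1/a$.
\item Geometric LPP (zero temperature): $P_a(k)=(1-e^{-a})e^{-ak}$ for $k\ge0$, with $M(a)=1/(e^a-1)$.
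\end{itemize}
Take $\omega_0\sim P_{2\alpha}$ and $\eta_0\sim P_{\alpha+u}$, where $\alpha>0$ and $u>-\alpha$. For $-\alpha<\kappa\le u\wedge0$, let $\nu_{u,\kappa}$ be the law of
\begin{equation}\label{eq:BC}
f(k)=S_2(k)+\Bigl(0\oplus\bigoplus_{\ell=1}^k\bigl[S_1(\ell)-S_2(\ell-1)-Y\bigr]\Bigr),\qquad k\in\N.
\end{equation}
Here $S_1,S_2$ are random walks from $0$ with step laws $P_{\alpha+\kappa}$ and $P_{\alpha-\kappa}$, $Y\sim P_{u-\kappa}$, and the three are independent. Each $\nu_{u,\kappa}$ is invariant \cite[Theorem 1.8 and Proposition 3.2]{BC}; see \cite[Appendix A.1]{DSY} for this form at zero temperature.

\begin{corollary}\label{cor:solvable}
In each of these models, the extremal invariant measures are exactly the $\nu_{u,\kappa}$ with $-\alpha<\kappa\le u\wedge0$. Let $f$ be independent of the weights. As $n\to\infty$, the profile of $h_{f,0}$ on row $n$ converges in law
\begin{enumerate}
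\item to $\nu_{u,\kappa}$, if $f(k)/k\to M(\alpha+\kappa)$ almost surely and $-\alpha<\kappa<u\wedge0$;
\item to $\nu_{u,u\wedge0}$, if $\limsup_kf(k)/k\le M(\alpha+u\wedge0)$ almost surely.
\end{enumerate}
\end{corollary}

For the log-gamma polymer this proves \cite[Conjecture 1.9]{BC}. The geometric case is that of \cite{DSY}, with $q=e^{-\alpha}$, $c=e^{-u}$ and $s=e^{-\kappa}$. The proof is in Section \ref{sec:cor}. We do not treat bounded bulk weights at zero temperature, or the half-space KPZ equation.

\subsection{Methods of proof and related literature}
We label a stationary eternal solution by its \emph{velocity}, the growth rate along the diagonal. Unlike the slope, this label is supplied by the ergodic theorem in time. The proof then has three parts.

\emph{Uniqueness} (Section \ref{sec:unique}). Backward paths coalesce, so each stationary solution of finite velocity is a Busemann function, and any two are ordered. Ordered solutions with equal velocity agree on the diagonal, and then everywhere. This replaces the line ensemble analysis of \cite{DSY}. The counting argument for coalescence is in the tradition of Burton--Keane \cite{BK} and Licea--Newman \cite{LN}; see \cite{WW,ADH} for half-plane first-passage percolation and \cite{JR} for polymers. The passage from coalescence to order and then to measurability in the weights is due, in full space, to Ahlberg and Hoffman \cite{AH}, and was developed for LPP and polymers in \cite{JRS25,JRS26}.

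\emph{The possible velocities} (Sections \ref{sec:shape} and \ref{sec:boundary}). Above $v_*$, we show that the wall can be removed, restored, or sent to infinity without changing the velocity. This matches half-space solutions with translation-invariant full-space ones, which exist at extreme tilts by \cite{MP,GRS,JR}. A mass transport argument shows that no other tilt occurs. At zero temperature this last fact also follows from \cite{JRSdiff}, under its hypotheses.

\emph{Attraction} (Section \ref{sec:1F1S}). As in \cite{DSY}, we squeeze a solution between stationary ones and use a point source as the lower bound in the minimal phase. Exit points are located by comparison with stationary solutions, in the spirit of \cite{BCS}.

\section{Preliminary results}\label{sec:prelim}
Two auxiliary models will be used. The \textbf{full-space model} has the first recursion in \eqref{eq:rec} at every site of $\Z^2$, with weights $\omega$. The \textbf{neutral model} on $\HH_k$ has weights $\omega$, and a site with $i-j=k$ sees only its lower neighbor. It is a translate of a half-space model whose boundary law is the bulk law, so all half-space results apply to it.

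\subsection{Ordering of solutions}
Every solution satisfies $h(y)\ge h(x)+G(x,y)$. For $i>n$ and $x$ above row $n$, put $K_n^i(x)=w_{(i,n+1)}+G((i,n+1),x)$. Then
\begin{equation}\label{eq:lin}
h(x)=\bigoplus_{i=n+1}^{x_1}\bigl[h(i,n)+K_n^i(x)\bigr].
\end{equation}
When the starting row $n$ is understood, $h^{\le a}$ and $h^{>a}$ denote the parts of this sum with $i\le a$ and $i>a$.

Write $h\preceq h'$ if $h(y)+h'(x)\le h(x)+h'(y)$ whenever $x_1\le y_1$ and $x_2\ge y_2$. This relation survives adding constants, pointwise limits, and $\oplus$-sums in either argument. For real-valued functions it says that $D=h'-h$ is nondecreasing along down-right paths. Two real-valued solutions have $D(d_{n+1})=D(n+1,n)$, so
\begin{equation}\label{eq:diagmono}
h\preceq h'\quad\Longrightarrow\quad n\mapsto D(d_n)\text{ is nondecreasing}.
\end{equation}
If $h$ and $h'$ satisfy the same bulk recursion at $x$, then
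\begin{equation}\label{eq:max}
D(x)\text{ lies between }D(x-e_1)\text{ and }D(x-e_2).
\end{equation}
At positive temperature it lies strictly between them unless they are equal. Note also that the horizontal increments of a solution, together with the weights, determine all its increments continuously.

\begin{lemma}\label{lem:mono}
\begin{enumerate}
\item Let $h,h'$ be real-valued on rows $\ge n$. Suppose that above row $n$, $h'$ is a solution, while $h$ satisfies the bulk recursion and has $h(x)\ge w_x+h(x-e_2)$ at boundary sites. If $h\ge h'$ on row $n$, then $h\ge h'$ above it. If $h'-h$ is nondecreasing along row $n$, then $h\preceq h'$.
\item For $n<i\le i'$ we have $K_n^i\preceq K_n^{i'}$. Hence solutions $h,h'$ started from row $n$ satisfy
\[
h^{\le a}\preceq h'^{>a},\qquad h^{\le i}\preceq K_n^i\preceq h^{>i},\qquad K_n^{n+1}\preceq h.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
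(i) Let $D=h'-h$. At a boundary site, $D(x)\le D(x-e_2)$. With \eqref{eq:max}, this gives the first claim by induction. For the second, assume $D$ is nondecreasing along row $j-1$, and move along row $j$ starting at the boundary. If $D(x-e_1)\le D(x-e_1-e_2)$, then $D(x-e_1)\le D(x-e_2)$. So \eqref{eq:max} gives $D(x-e_1)\le D(x)\le D(x-e_2)$, which continues the induction.

(ii) Apply (i) to the initial values $l\mapsto-L|l-i|$ and $l\mapsto-L|l-i'|$, and let $L\to\infty$ in \eqref{eq:lin}. The other relations follow by taking $\oplus$-sums.
\end{proof}

\subsection{Stationary solutions}
Eternal solutions are considered up to additive constants. Given a random one, $b$, let $\F_n$ be generated by the weights and the increments of $b$ on rows $\le n$. We call $b$ \textbf{stationary} if the joint law of the weights and increments is invariant under translation by $d_1$, and the weights above row $n$ are independent of $\F_n$ for every $n$. In the full-space model we further require invariance under all translations, and integrable increments.

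The profile of a stationary solution has an invariant law. Conversely, running the Markov chain of profiles in stationarity for all $n\in\Z$ turns an invariant measure into a stationary solution, and the measure determines the joint law of $(w,b)$. The same holds for jointly invariant measures and tuples of solutions. We use two standard facts about Markov chains on Polish spaces \cite{Hai}: an invariant measure is extremal exactly when the stationary chain is ergodic, and every invariant measure is a mixture of extremal ones.

Finitely many stationary solutions of one model can be sampled \emph{conditionally independently} given the weights. This coupling is jointly stationary. For each solution, the conditional law of its increments on rows $\le n$ depends only on the weights on those rows. So the weights above row $n$ remain independent of the joint $\F_n$.

For a stationary $b$, the sequence $b(x+d_{n+1})-b(x+d_n)$ is stationary and bounded below by a sum of two weights. By the ergodic theorem, $b(x+d_n)/n$ has a common almost sure limit in $(-\infty,\infty]$ as $n\to\pm\infty$. The limit does not depend on $x$, since a stationary sequence is $o(n)$ in probability. If it is deterministic, we call it the \textbf{velocity} $v$ of $b$, and then $\Ex[b(x+d_1)-b(x)]=v$ for all $x$. We record three consequences.
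\begin{itemize}
\item The solution attached to an extremal measure $\nu$ has a velocity, namely $\int f(1)\,d\nu+\Ex\eta_0$. A stationary solution that is a covariant function of the weights is ergodic, so its profile law is extremal.
\item If $b$ has velocity $v$ and $(b'-b)(x+d_n)$ is a stationary sequence, then $b'$ has velocity $v$.
\item The increments $b(x+e_1)-b(x)$ and $b(x+d_1)-b(x+e_1)$ are each bounded below by a weight, and their sum has mean $v$. So if $v<\infty$,
\begin{equation}\label{eq:L1}
\sup_{x\in\HH}\Ex|b(x+e_1)-b(x)|<\infty.
\end{equation}
\end{itemize}

\subsection{Backward paths}
Let $b$ be a stationary solution. Draw an arrow from each site $x$ to $x-e_1$ (left) or $x-e_2$ (down). Boundary arrows point down. A bulk arrow points left with probability $\varphi(b(x-e_1)-b(x-e_2))$, where $\varphi(t)=1/(1+e^{-t})$ at positive temperature and $\varphi(t)=\mathbf 1\{t>0\}$ at zero temperature. The choices are made with independent uniform variables, one per site, and those on rows $\le n$ are added to $\F_n$.

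Let $\gamma^x$ be the path that follows the arrows from $x$. In the half-space, let $\zeta_n(x)$ be the column at which it enters row $n<x_2$. At positive temperature, the transition probabilities telescope to
\begin{equation}\label{eq:hit}
\Pp(y\in\gamma^x\mid w,b)=e^{b(y)+G(y,x)-b(x)},\qquad \Pp(\zeta_n(x)=i\mid w,b)=e^{b(i,n)+K_n^i(x)-b(x)}.
\end{equation}
At zero temperature, these exponents vanish for $y\in\gamma^x$ and for $i=\zeta_n(x)$, respectively. The statements about $y$ also hold in full space, with $\GFS$.

\begin{lemma}\label{lem:energy}
\begin{enumerate}
\item Put $\delta_A=\Ex\varphi(\omega_0-A)\in(0,1]$. Let $I$ be a finite set of columns such that $(i-1,n+1)$ is a bulk site for each $i\in I$. On the event that $b(i,n)-b(i-1,n)\le A$ for all $i\in I$,
\[
\Pp\bigl(\text{the arrows at $(i,n+1)$, $i\in I$, all point left}\mid\F_n\bigr)\ge\delta_A^{|I|}.
\]
\item Let $x=(k+1,0)$ with $k\ge1$, and normalize $b(d_{-1})=0$. Let $\mathcal G$ be generated by $\F_{-1}$ and all weights and uniform variables on rows $0$ and $1$, except $\omega_x$ and the uniform variable at $x+e_2$. Then $b(x)-\omega_x$, $b(x+e_2-e_1)$ and the paths $\gamma^x,\gamma^{x-e_1}$ are $\mathcal G$-measurable. Given $\mathcal G$, the arrow at $x+e_2$ points down with positive probability.
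\end{enumerate}
\end{lemma}
\begin{proof}
(i) On this event $b(i-1,n+1)-b(i,n)\ge\omega_{(i-1,n+1)}-A$. These weights are independent of each other and of $\F_n$, and $\varphi$ is nondecreasing. At zero temperature, $\delta_A>0$ because $\omega_0$ is unbounded above.

(ii) Measurability is read off from \eqref{eq:rec}. The last claim is clear at positive temperature. At zero temperature the arrow points down once $\omega_x$, which is independent of $\mathcal G$, exceeds a $\mathcal G$-measurable threshold.
\end{proof}

\section{The shape function and full-space solutions}\label{sec:shape}

\subsection{Inputs and convexity}
Let $\K=\{m\in\R^2:m\cdot z\ge g(z)\text{ for all }z\in\R^2_{\ge0}\}$. A full-space solution $B$ \textbf{has tilt} $m\in\R^2$ if almost surely $B(x)-B(0)=m\cdot x+o(|x|)$ as $|x|\to\infty$ in $\Z^2$. We quote the following for both temperatures; the sources use the reflected lattice $x\mapsto-x$.

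\begin{proposition}\label{prop:inputs}
\begin{enumerate}
\item \textup{(\cite{Mar,RS}; see \cite[Section 2]{JR})} The function $g$ is continuous, concave, symmetric and homogeneous of degree one on $\R_{\ge0}^2$, with $g(0,1)=\Ex\omega_0$. Almost surely, $\GFS(-z,0)=g(z)+o(|z|)$ as $|z|\to\infty$ in $\Z_{\ge0}^2$. For such $z$, $g(z)=\lim_n\Ex\GFS(0,nz)/n\ge\Ex\GFS(0,z)$.
\item \textup{(\cite[Theorem 4.4]{JR})} A stationary full-space solution that is ergodic under the translation group has tilt $m$, where $m_r=\Ex[B(e_r)-B(0)]$.
\item \textup{(\cite[Theorems 4.4, 4.7 and Lemma 4.5]{JR})} For each extreme point $m$ of $\K$, that is, each one-sided gradient of $g$, there is a stationary full-space solution with tilt $m$ and mean increments $m_1,m_2$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:convex}
\begin{enumerate}
\item We have $g(1,1)\le v_*<\infty$.
\item We have $\rho'(0+)=\infty$. Hence $m_1,m_2>\Ex\omega_0$ for all $m\in\K$, and $\Theta$ is unbounded.
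\item The map $\theta\mapsto m(\theta)=(\theta,V(\theta)-\theta)$ is a bijection from $\Theta$ onto the set of extreme points of $\K$ with $m_1\ge m_2$ and $m_1+m_2>v_*$. The function $V$ is not affine near any point of $\Theta$, and $\theta_*\ge g(1,1)/2$.
\item Let $B^\theta$ be the solution of Proposition \ref{prop:inputs}\textup{(iii)} with tilt $m(\theta)$. Then $B^\theta(e_1)-B^\theta(0)\to\infty$ in probability as $\theta\to\infty$ in $\Theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Finiteness follows from $G(d_0,d_n)\le\GFS(d_0,d_n)+\sum_{l=1}^n(|\eta_l|+|\omega_{d_l}|)$. For the lower bound, fix $L$ and force paths through the points $((j+1)L+1,jL)$, $0\le j\le k$. The squares between consecutive points lie in $\HH_1$, so $\Ex G(d_0,d_{(k+1)L+1})\ge k\,\Ex\GFS(0,d_L)-C_L$. Let $k\to\infty$ and then $L\to\infty$.

(ii) Put
\[
Y_n=\GFS((0,-n),e_1)-\sum_{j=0}^{n-1}\omega_{(0,-j)}=\omega_{e_1}+\bigoplus_{l=0}^n\sum_{r=1}^l\bigl(\omega_{(1,-r)}-\omega_{(0,1-r)}\bigr).
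\]
The inner sum is a nondegenerate symmetric random walk, so $Y_n\uparrow\infty$ almost surely. Thus $n(\rho(1/n)-\rho(0))=g(1,n)-n\Ex\omega_0\ge\Ex Y_n\to\infty$.

(iii) The set $\K$ is the epigraph of the nonincreasing convex function $\rho^*(\theta)=\sup_{s\ge0}[\rho(s)-\theta s]$. Let $\theta_c=g(1,1)/2$. Concavity and symmetry give
\begin{equation}\label{eq:gc}
g(z)\le\theta_c(z_1+z_2).
\end{equation}
So $s=1$ is a maximizer for $\theta=\theta_c$, and $\rho^*(\theta_c)=\theta_c$. For $\theta>\theta_c$ the maximizers lie in $(0,1]$, by concavity and (ii). Hence $V(\theta)=\theta+\rho^*(\theta)$ on $[\theta_c,\infty)$, and $\theta_*\ge\theta_c$ by (i).

The points of the graph of $\rho^*$ with $m_1\ge m_2$ and $m_1+m_2>v_*$ are therefore the $m(\theta)$ with $\theta>\theta_*$. For these, $s=1$ is not a maximizer, since $V(\theta)>g(1,1)$. Such a point is extreme exactly when $\rho^*$ is not affine near $\theta$. By Legendre duality, $\rho^*$ is affine near $\theta$ exactly when $\theta$ lies strictly between the one-sided derivatives of $\rho$ at a maximizer. In that case the maximizer is unique and $\theta\notin\Theta$. Otherwise $\theta\in\Theta$.

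(iv) Let $R_n=B^\theta(0)-B^\theta(0,-n)-\sum_{j=0}^{n-1}\omega_{(0,-j)}\ge0$. Then $B^\theta(e_1)-B^\theta(0)\ge Y_n-R_n$. For fixed $n$, $\Ex R_n=n(\rho^*(\theta)-\rho(0))\to0$ as $\theta\to\infty$, by continuity of $\rho$ at $0$. Since $Y_n\uparrow\infty$, the claim follows.
\end{proof}

\subsection{Only extreme tilts occur}

\begin{proposition}\label{prop:extreme}
If a stationary full-space solution $B$ has tilt $m$, then $m$ is an extreme point of $\K$.
\end{proposition}
\begin{proof}
We have $B(0)=\bigoplus[B(-z)+\GFS(-z,0)]$, the sum running over $z\in\Z^2_{\ge0}$ with $z_1+z_2=n$. Dividing by $n$ and using Proposition \ref{prop:inputs}(i), we see that $\max[g(\xi)-m\cdot\xi]=0$ over $\xi\in\R_{\ge0}^2$ with $\xi_1+\xi_2=1$. So $m$ lies in a face $\{m'\in\K:m'\cdot\xi=g(\xi)\}$. By Lemma \ref{lem:convex}(ii), $\xi_1,\xi_2>0$ and this face is a compact segment.

Suppose $m$ is not extreme. Then $m=(1-\lambda)m^-+\lambda m^+$ with $0<\lambda<1$, where $m^\pm$ are extreme and $m^-_1<m^+_1$. Take stationary solutions $B^\pm$ with tilts $m^\pm$. Couple $B^-,B,B^+$ conditionally independently, and let all three vanish at $0$. For $\tau\in\R$, the function $(B^-+\tau)\oplus B^+$ is a solution. Define
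\[
D_\tau=\bigl((B^-+\tau)\oplus B^+\bigr)-B,\qquad\phi_n(\tau)=\min_{i\in\Z}D_\tau(i,n).
\]
We show that $\phi_n$ grows sublinearly in $n$, that it must then be constant in $n$, and that this is impossible.

\smallskip\noindent\textbf{Step 1.} Let $\ell(x)=(m^+-m^-)\cdot x$. Almost surely, uniformly in $\tau$,
\[
D_\tau(x)=(1-\lambda)\tau+\max\bigl\{\lambda(\tau-\ell(x)),\,(1-\lambda)(\ell(x)-\tau)\bigr\}+o(|x|)+O(1).
\]
Since $\ell(e_1)>0$, sites $x$ on row $n$ satisfy $|x|\le C(|\ell(x)-\tau|+|\tau|+|n|)$, and one of them has $|\ell(x)-\tau|\le\ell(e_1)$. So the minimum defining $\phi_n(\tau)$ is attained on a nonempty finite set, and for each fixed $C'$,
\begin{equation}\label{eq:phi}
\phi_n(\tau)=(1-\lambda)\tau+o(N)\qquad\text{uniformly in }|n|,|\tau|\le C'N.
\end{equation}
Also, $\phi_n$ is $1$-Lipschitz in $\tau$.

\smallskip\noindent\textbf{Step 2.} We claim that $\phi_{n+1}\ge\phi_n$ and $\Pp(\phi_1(0)>\phi_0(0))>0$. Let $x$ be the leftmost minimizer of $D_\tau$ on row $n+1$. Then $D_\tau(x-e_1)>D_\tau(x)$, so \eqref{eq:max} gives $D_\tau(x-e_2)\le D_\tau(x)$. At positive temperature this inequality is strict, and the claim follows.

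At zero temperature the $B$-arrow at $x$ points down, because a left arrow would give $D_\tau(x)\ge D_\tau(x-e_1)$. So if $\phi_1(0)=\phi_0(0)$, the arrow above some minimizer of $D_0$ on row $0$ points down. The set of these minimizers is finite and $\F_0$-measurable. By Lemma \ref{lem:energy}(i), with positive probability all the arrows above it point left. This proves the claim.

\smallskip\noindent\textbf{Step 3.} Let $i_n(\tau)=\min\{i:(B^+-B^-)(i,n)\ge\tau\}$, which is finite as $\ell(e_1)>0$. Set
\[
A(i,n)=\int_\R\bigl(\phi_{n+1}(\tau)-\phi_n(\tau)\bigr)\mathbf 1\{i_n(\tau)=i\}\,d\tau\ \ge0.
\]
Adding constants to $B^-,B,B^+$ translates the variable $\tau$ and adds a common constant to all $\phi_n$. This leaves $A$ unchanged. Hence $A$ is a covariant function of the increments, and it is a stationary field on $\Z^2$.

If $i_n(\tau)=i$, then $(B^+-B^-)(i-1,n)<\tau\le(B^+-B^-)(i,n)$. For $0\le i,n<N$ and $N$ large, this forces $|\tau|\le C'N$. By Step 2 and \eqref{eq:phi}, almost surely
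\[
\sum_{0\le i,n<N}A(i,n)\le\int_{-C'N}^{C'N}\bigl(\phi_N(\tau)-\phi_0(\tau)\bigr)\,d\tau=o(N^2).
\]
Bounded convergence gives $\Ex[A(0)\wedge1]=0$, so $A\equiv0$. Thus $\phi_1(\tau)=\phi_0(\tau)$ for almost every $\tau$, and by continuity for $\tau=0$. This contradicts Step 2.
\end{proof}

\section{Coalescence and uniqueness for a given velocity}\label{sec:unique}

\subsection{Coalescence of backward paths}

\begin{proposition}\label{prop:coal}
Let $b$ be a stationary half-space solution with finite velocity. Almost surely, all the paths $\gamma^x$, $x\in\HH$, coalesce.
\end{proposition}
\begin{proof}
Write $x\sim y$ if $\gamma^x$ and $\gamma^y$ meet, after which they agree. This is an equivalence relation. Paths cannot cross without meeting, so each class meets each row in an interval. Each class also meets the diagonal in an interval. Indeed, for $l<m<n$, the path from $d_m$ enters row $l$ between $d_l$ and the entry point of the path from $d_n$.

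\smallskip\noindent\textbf{Step 1: the diagonal.} Let $q=\Pp(d_0\not\sim d_1)$, and suppose $q>0$. Fix $N$, and let $\mathcal C_n$ be the set of classes meeting the segment $\{(i,n):n\le i\le N\}$. A path from the segment on row $n+1$ enters the one on row $n$, so $\mathcal C_{n+1}\subseteq\mathcal C_n$. The classes of $d_n,\dots,d_N$ thus belong to $\mathcal C_n$, and
\[
\Ex|\mathcal C_n|\ge q(N-n),\qquad|\mathcal C_0|\le N+1.
\]
The partition of the segment on row $n$ into classes is $\F_n$-measurable. Call a block $I$ of this partition \emph{good} if $\min I\ge n+3$, $|I|\le L$, and $b(i,n)-b(i-1,n)\le A$ for all $i\in I$. By \eqref{eq:L1} and Markov's inequality, the expected number of other blocks is at most $3+(N+1)/L+CN/A$. Choose $L$ and $A$ so that this is at most $qN/4$ for large $N$.

If all arrows directly above a block point left, its class is absent from $\mathcal C_{n+1}$. By Lemma \ref{lem:energy}(i), for $0\le n\le N/2$,
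\[
\Ex|\mathcal C_n|-\Ex|\mathcal C_{n+1}|\ge\delta_A^L\,qN/4.
\]
Summing over $n$ gives $N+1\ge\delta_A^LqN^2/8$, which is false for large $N$. Hence $q=0$.

\smallskip\noindent\textbf{Step 2: the bulk.} We show by induction on $k$ that all sites with $i-j\le k$ are equivalent. For $k=1$ this holds by Step 1, because the arrow at $d_{n+1}$ points to $(n+1,n)$. Assume it for some $k\ge1$, and let $x=(k+1,0)$. If $\Pp(x\not\sim x-e_1)>0$, then by Lemma \ref{lem:energy}(ii), with positive probability $x+e_2\sim x\not\sim x-e_1$. Both $x+e_2$ and $x-e_1$ have $i-j=k$, a contradiction. Stationarity completes the induction.
\end{proof}

\begin{corollary}\label{cor:Buse}
For such a $b$, let $i_N=\zeta_{-N}(0)$. For every $x\in\HH$,
\[
K_{-N}^{i_N}(x)-K_{-N}^{i_N}(0)\longrightarrow b(x)-b(0)\qquad\text{in probability}.
\]
\end{corollary}
\begin{proof}
By Proposition \ref{prop:coal}, $\Pp(\zeta_{-N}(x)\ne i_N)\to0$. At zero temperature the two sides are equal off this event. At positive temperature, let $p_x(i)=\Pp(\zeta_{-N}(x)=i\mid w,b)$. Then
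\[
\Ex\Bigl|\frac{p_x(i_N)}{p_0(i_N)}-1\Bigr|\le\Ex\sum_i|p_x(i)-p_0(i)|\le2\,\Pp(\zeta_{-N}(x)\ne i_N)\to0.
\]
By \eqref{eq:hit}, $\log(p_x(i_N)/p_0(i_N))$ is the difference of the two sides.
\end{proof}

\subsection{Order and uniqueness}
Let $\mathcal V$ be the set of finite velocities of stationary half-space solutions.

\begin{proposition}\label{prop:unique}
For each $v\in\mathcal V$ there is a covariant function $W_v$ of the weights such that every stationary solution with velocity $v$ has the increments of $W_v$ almost surely. If $v<v'$ are in $\mathcal V$, then $W_v\preceq W_{v'}$ almost surely. If $v_k\to v$ monotonically within $\mathcal V$, the increments of $W_{v_k}$ converge almost surely to those of $W_v$.
\end{proposition}
\begin{proof}
Let $b,b'$ be stationary solutions with finite velocities $v\le v'$, coupled conditionally independently, and let $D=b'-b$. Choose a subsequence along which Corollary \ref{cor:Buse} holds almost surely for all $x$ and for both solutions. Along it, either $i_N\le i_N'$ infinitely often or $i_N'\le i_N$ infinitely often. By Lemma \ref{lem:mono}(ii), almost surely $b\preceq b'$ or $b'\preceq b$. If $v<v'$, then $D(d_n)\to\infty$, and \eqref{eq:diagmono} rules out the second alternative.

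Now let $v=v'$. The sequence $D(d_n)$ is monotone and $o(n)$. So the stationary sequence $|D(d_{n+1})-D(d_n)|$ has averages tending to $0$, and it vanishes almost surely. Normalize $b(d_{-1})=b'(d_{-1})=0$. Then $D=0$ on $\{i-j\le1\}$.

Assume $D=0$ on $\{i-j\le k\}$ for some $k\ge1$, and let $x=(k+1,0)$. Comparing the two recursions at $x+e_2$ gives
\[
t\oplus b(x)=t\oplus b'(x),\qquad\text{where }t=b(x+e_2-e_1)=b'(x+e_2-e_1).
\]
At positive temperature this yields $D(x)=0$. At zero temperature, form $\mathcal G$ as in Lemma \ref{lem:energy}(ii) from the joint $\F_{-1}$. Then $t$, $b(x)-\omega_x$, $b'(x)-\omega_x$ and $D(x)$ are $\mathcal G$-measurable. Given $\mathcal G$, both $b(x)$ and $b'(x)$ exceed $t$ with positive probability, and on that event $D(x)=0$. Hence $D(x)=0$ almost surely. By stationarity and induction, $D\equiv0$.

Conditionally independent variables that are almost surely equal are functions of the conditioning variable. This defines $W_v$. By stationarity it is covariant, and its increments on rows $\le n$ depend only on the weights on those rows.

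For the last claim, the horizontal increments of $W_{v_k}$ are monotone in $k$ and lie between those of $W_{v_1}$ and $W_v$. Their limits define a stationary solution that is a covariant function of the weights. By dominated convergence it has velocity $v$, so it is $W_v$.
\end{proof}

\begin{lemma}\label{lem:min}
We have $v_*=\min\mathcal V$. As $N\to\infty$, the increments of $G(d_{-N},\cdot)$ converge almost surely to those of $W_{v_*}$.
\end{lemma}
\begin{proof}
Every velocity is at least $v_*$, because $b(d_n)-b(d_0)\ge G(d_0,d_n)$. The function $G(d_{-N+1},\cdot)$ differs from $K_{-N}^{-N+1}$ by a constant, and $G(d_{-N},\cdot)$ is a solution above row $-N$. By Lemma \ref{lem:mono}(ii), the horizontal increments of $G(d_{-N},\cdot)$ are therefore nondecreasing in $N$. With $a_N=\Ex G(d_0,d_N)$, the difference
\[
a_{N+1}-a_N=\Ex\eta_0+\Ex\bigl[G(d_{-N},e_1)-G(d_{-N},0)\bigr]
\]
is nondecreasing, so it increases to $\lim a_N/N=v_*$. Since $G(d_{-N},ke_1)\le G(d_{-N},d_k)-G(ke_1,d_k)$,
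\[
\Ex\bigl[G(d_{-N},ke_1)-G(d_{-N},0)\bigr]\le kv_*-\Ex G(ke_1,d_k).
\]
Thus the limiting increments are finite. They define a stationary solution that is a covariant function of the weights. Its velocity is $v_*$ by monotone convergence.
\end{proof}

\begin{lemma}\label{lem:infinite}
If a stationary solution $b$ has infinite velocity, then almost surely $W_v\preceq b$ for each $v\in\mathcal V$.
\end{lemma}
\begin{proof}
Work along a subsequence on which Corollary \ref{cor:Buse} holds almost surely for $W_v$, and write $K_N=K_{-N}^{i_N}$. Split $b$ on row $-N$ at column $i_N$. By Lemma \ref{lem:mono}(ii), $b^{\le i_N}\preceq K_N\preceq b^{>i_N}$.

Fix $x\in\HH$ and $n\ge-x_2$. For large $N$, $K_N$ is finite at $d_{-n}$, hence at all sites above and to the right of it. The difference $K_N-b^{\le i_N}$ is nondecreasing along the diagonal, as in \eqref{eq:diagmono}, and along rows. Therefore
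\[
\limsup_Nb^{\le i_N}(x)\le b(d_{-n})+W_v(x)-W_v(d_{-n}).
\]
The right side tends to $-\infty$ as $n\to\infty$. Hence $b^{>i_N}\to b$ pointwise. Passing to the limit in $K_N-K_N(0)\preceq b^{>i_N}$ gives the claim.
\end{proof}

\section{Removing and restoring the boundary}\label{sec:boundary}

\subsection{Transferring solutions between models}

\begin{lemma}\label{lem:remove}
Let $b$ be either
\begin{enumerate}[label=(\alph*)]
\item a stationary half-space solution with velocity $v\in(v_*,\infty]$, or
\item a stationary full-space solution with tilt $m$, where $m_1\ge m_2$ and $v:=m_1+m_2>g(1,1)$.
\end{enumerate}
Then the neutral model on $\HH_1$ has a stationary solution $b^\circ$ with velocity $v$ such that $b^\circ\le b$ and $b\preceq b^\circ$.
\end{lemma}
\begin{proof}
Let $c_N$ solve the neutral model on $\HH_1$ above row $-N$, starting from the values of $b$ on that row. Lemma \ref{lem:mono}(i), applied in the neutral model, gives $c_N\le b$ and $b\preceq c_N$, and then $c_{N+1}\le c_N$. Let $b^\circ=\lim_Nc_N$. It satisfies the neutral recursion, possibly with the value $-\infty$. On rows $\le n$, the difference $b^\circ-b$ is an $\F_n$-measurable covariant function of the weights and increments. So it only remains to prove that $b^\circ$ is finite.

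We first show that $\gamma^0$ has only finitely many sites outside $\HH_1$. In case (a), the possible sites are the $d_{-n}$, and
\[
\tfrac1n\bigl[b(d_{-n})+G(d_{-n},0)-b(0)\bigr]\to v_*-v<0.
\]
In case (b), they are the $-z$ with $z_1\ge z_2\ge0$. For these, $m\cdot z\ge v(z_1+z_2)/2$. By \eqref{eq:gc} and Proposition \ref{prop:inputs}(i),
\[
b(-z)+\GFS(-z,0)-b(0)\le-\tfrac12\bigl(v-g(1,1)\bigr)(z_1+z_2)+o(|z|).
\]
In both cases the claim follows from \eqref{eq:hit} and the conditional Borel--Cantelli lemma at positive temperature, and directly at zero temperature.

So almost surely some $y\in\HH_1$ has $\Pp(\gamma^y\subset\HH_1\mid w,b)>0$. At zero temperature, $c_N(y)=b(y)$ for such a $y$. At positive temperature, $e^{c_N(y)-b(y)}$ is the conditional probability that $\gamma^y$ stays in $\HH_1$ until it enters row $-N$. Either way, $b^\circ(y)>-\infty$. By Poincar\'e recurrence, $b^\circ(y-d_n)>-\infty$ for infinitely many $n\ge0$. Any $x\in\HH_1$ can be reached within $\HH_1$ from $y-d_n$ when $n$ is large. The recursion then gives $b^\circ(x)>-\infty$.
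\end{proof}

\begin{lemma}\label{lem:restore}
Let $c$ be a stationary solution of the neutral model on $\HH_1$ with velocity $v\in(v_*,\infty)$, and take $\eta$ independent of $(\omega,c)$. There is a stationary half-space solution $\hat c$ with velocity $v$ such that $\hat c\ge c$ and $\hat c\preceq c$ on $\HH_1$.
\end{lemma}
\begin{proof}
Let $h_N$ be the half-space solution started from the values of $c$ on row $-N$. Lemma \ref{lem:mono}(i), applied in the neutral model, gives $h_N\ge c$ and $h_N\preceq c$ on $\HH_1$. Set $c=-\infty$ on the diagonal. Sorting paths by their first visit to the diagonal gives
\[
h_N(x)=c(x)\oplus\bigoplus_{-N<l\le x_2}\bigl[c(l,l-1)+\eta_l+G(d_l,x)\bigr].
\]
As $l\to-\infty$, we have $c(l,l-1)=vl+o(|l|)$ and $\eta_l=o(|l|)$. Also, $G(d_l,x)\le G(d_l,d_{x_1})-G(x,d_{x_1})=v_*|l|+o(|l|)$. So the $l$th term is at most $-(v-v_*)|l|+o(|l|)$, and $h_N$ increases to a finite eternal solution $\hat c$. By the formula, $\hat c-c$ is a covariant function of the weights and increments on the current and lower rows. Hence $\hat c$ is stationary with velocity $v$.
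\end{proof}

\subsection{The set of velocities}

\begin{proposition}\label{prop:exist}
If $\theta\in\Theta$, then $V(\theta)\in\mathcal V$. Almost surely, as $|x|\to\infty$ in $\HH$,
\begin{equation}\label{eq:LLN}
W_{V(\theta)}(x)-W_{V(\theta)}(0)=m(\theta)\cdot x+o(|x|).
\end{equation}
\end{proposition}
\begin{proof}
Let $B=B^\theta$, $c=B^\circ$ and $W=\hat c$. Lemmas \ref{lem:remove} and \ref{lem:restore} apply because $V(\theta)>v_*\ge g(1,1)$. So $W$ is stationary with velocity $V(\theta)$. The functions $c-B$ and $c-W$ are nonpositive and nondecreasing along rows. Hence
\[
\sup_{i>n}|W(i,n)-B(i,n)|\le|(c-B)(n+1,n)|+|(c-W)(n+1,n)|.
\]
The right side is $o(|n|)$, because the three solutions have the same velocity. As $B$ has tilt $m(\theta)$, \eqref{eq:LLN} follows on $\HH_1$. On the diagonal it is the definition of the velocity.
\end{proof}

\begin{proposition}\label{prop:all}
We have $\mathcal V=\{v_*\}\cup V(\Theta)$, and no stationary solution has infinite velocity.
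\end{proposition}
\begin{proof}
By Lemma \ref{lem:min} and Proposition \ref{prop:exist}, it suffices to consider a stationary solution $b$ with velocity $v>v_*$ and show that $v\in V(\Theta)$.

\smallskip\noindent\textbf{Case 1: $v<\infty$.} By Lemma \ref{lem:remove}, the neutral model has a stationary solution with velocity $v$. By Proposition \ref{prop:unique}, on each $\HH_k$ this solution is a function $U_k$ of $\omega$, and these functions are translates of one another.

The constant $v_*$ of the neutral model is at most $g(1,1)<v$, since its paths are full-space paths. So Lemma \ref{lem:remove}(a) applies to $U_k$ and produces a stationary solution on $\HH_{k+1}$ with velocity $v$. By uniqueness this is $U_{k+1}$. Hence $U_k\preceq U_{k+1}$.

Thus, as $k\to-\infty$, the horizontal increments of $U_k$ decrease and the vertical ones increase. Both are bounded below by weights, and $\Ex[U_k(x+d_1)-U_k(x)]=v$. So they converge almost surely and in $L^1$. The limit is a full-space solution $B$. It is a function of $\omega$, covariant under translation by $d_1$ and by $e_1$, and its increments on rows $\le n$ depend only on the weights there. So $B$ is stationary and ergodic.

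By Proposition \ref{prop:inputs}(ii), $B$ has a tilt $m$ with $m_1+m_2=v$. By Proposition \ref{prop:extreme}, $m$ is extreme in $\K$. By symmetry, so is $(m_2,m_1)$. Lemma \ref{lem:convex}(iii), applied to one of these two points, gives $v\in V(\Theta)$.

\smallskip\noindent\textbf{Case 2: $v=\infty$.} Then $b^\circ$ is a neutral solution with infinite velocity. For $\theta\in\Theta$, let $U^\theta$ be the neutral solution on $\HH_1$ with velocity $V(\theta)$, as a function of the weights. By Lemma \ref{lem:infinite},
\[
b^\circ(2,0)-b^\circ(1,0)\ge U^\theta(2,0)-U^\theta(1,0)\qquad\text{almost surely}.
\]
Now $U^\theta$ has the increments of $(B^\theta)^\circ$, and $B^\theta\preceq(B^\theta)^\circ$. By Lemma \ref{lem:convex}(iv), the right side tends to $\infty$ in probability as $\theta\to\infty$. This contradicts the finiteness of $b^\circ$.
\end{proof}

\section{Completing the proofs of the main theorems}
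Put $W^*=W_{v_*}$ and $W^\theta=W_{V(\theta)}$ for $\theta\in\Theta$, normalized to vanish at $0$. Let $\mu_*$ and $\mu_\theta$ be the laws of their profiles.

\subsection{Proof of the classification}\label{sec:class}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:joint}]
Let $(b_1,\dots,b_m)$ be the stationary tuple attached to an extremal jointly invariant measure. By ergodicity, each $b_r$ has a velocity. By Propositions \ref{prop:all} and \ref{prop:unique}, $b_r$ has the increments of $W^{\theta_r}$ for some $\theta_r\in\Theta\cup\{*\}$. Conversely, the profiles of $(W^{\theta_1},\dots,W^{\theta_m})$ form a stationary chain that is a factor of the i.i.d.\ rows of weights. This chain is ergodic, so its law is extremal. This proves Theorem \ref{thm:joint} and, with $m=1$, Theorem \ref{thm:main}(iii). Part (ii) is Lemma \ref{lem:min} after a diagonal shift.

For (i), $\mu_\theta$ has slope $\theta$ by \eqref{eq:LLN}. Let $b$ be attached to any invariant measure with slope $\theta$. By stationarity, the profiles of $b$ and $W^\theta$ on row $-N$ differ by $o(N)$ in probability, uniformly over their first $N$ entries. By \eqref{eq:lin},
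\[
b(0)-b(d_{-N})=W^\theta(0)-W^\theta(d_{-N})+o(N)\qquad\text{in probability}.
\]
So $b$ has velocity $V(\theta)$, and Proposition \ref{prop:unique} shows that the measure is $\mu_\theta$.
\end{proof}

\subsection{Proof of the one force--one solution principle}\label{sec:1F1S}
Let $\theta\in\Theta\cup\{\theta_*\}$, and let $h_N$ be a solution started from row $-N$ for each $N$. Say that $(h_N)$ has \textbf{type} $\theta$ if
\[
h_N(-N+k,-N)\le\theta k+o(N)\ \text{ uniformly in }1\le k\le2N,\qquad h_N(x)\ge V(\theta)N-o(N)\ \text{ for each }x.
\]
For $\theta\in\Theta$, \eqref{eq:LLN} shows that $W^\theta-W^\theta(d_{-N})$ satisfies both conditions with equality. Write $\nabla h(x)=h(x+e_1)-h(x)$.

\begin{lemma}\label{lem:type}
Let $\theta_1<\theta_2<\theta_3$ with $\theta_2\in\Theta$, and suppose \eqref{eq:LLN} holds for $\theta_2$. If $(h_N)$ has type $\theta_1$ and $(h'_N)$ has type $\theta_3$, then $\limsup_N[\nabla h_N(x)-\nabla h'_N(x)]\le0$ for every $x$.
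\end{lemma}
\begin{proof}
The function $V$ is convex and not affine near $\theta_2$, so we can choose $a$ with
\[
\frac{V(\theta_2)-V(\theta_1)}{\theta_2-\theta_1}<a<\frac{V(\theta_3)-V(\theta_2)}{\theta_3-\theta_2}.
\]
Split both solutions at column $a_N=-N+aN$. The initial values of $h_N$ with $aN<k\le2N$ are at most $\theta_2k-(\theta_2-\theta_1)aN+o(N)$. Those of $h'_N$ with $k\le aN$ are at most $\theta_2k+(\theta_3-\theta_2)aN+o(N)$. Comparing with $W^{\theta_2}-W^{\theta_2}(d_{-N})$ through \eqref{eq:lin} gives, for fixed $y$,
\[
h_N^{>a_N}(y)\le\bigl(V(\theta_2)-(\theta_2-\theta_1)a\bigr)N+o(N),\qquad h_N'^{\,\le a_N}(y)\le\bigl(V(\theta_2)+(\theta_3-\theta_2)a\bigr)N+o(N).
\]
The two coefficients are strictly less than $V(\theta_1)$ and $V(\theta_3)$, respectively. Hence $h_N-h_N^{\le a_N}\to0$ and $h'_N-h_N'^{\,>a_N}\to0$ pointwise. By Lemma \ref{lem:mono}(ii), $h_N^{\le a_N}\preceq h_N'^{\,>a_N}$, and the claim follows.
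\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1F1S}]
The first assertion is contained in Proposition \ref{prop:unique}. For (i) and (ii) it suffices to prove convergence of horizontal increments.

(i) Choose strictly monotone sequences $\theta_j^-\uparrow\theta$ and $\theta_j^+\downarrow\theta$ in $\Theta$. Work on the full-probability event where \eqref{eq:LLN} holds for $\theta$ and all $\theta_j^\pm$, and where $W^{\theta_j^\pm}\to W^\theta$ as in Proposition \ref{prop:unique}. This event does not involve $f$.

If $f(k)/k\to\theta$, the initial values of $h_{f,-N}$ are within $o(N)$ of those of $W^\theta-W^\theta(d_{-N})$ for $k\le2N$. By \eqref{eq:lin}, $(h_{f,-N})$ has type $\theta$. Lemma \ref{lem:type}, with $\theta_{j+1}^\pm$ as the middle point, gives
\[
\nabla W^{\theta_j^-}(x)\le\liminf_N\nabla h_{f,-N}(x)\le\limsup_N\nabla h_{f,-N}(x)\le\nabla W^{\theta_j^+}(x).
\]
Let $j\to\infty$.

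(ii) Choose $\theta_j\downarrow\theta_*$ strictly decreasing in $\Theta$. Then $V(\theta_j)\downarrow v_*$, so $W^{\theta_j}\to W^*$ almost surely. Also,
\[
h_{f,-N}(x)\ge f(1)+\eta_{-N+1}+G(d_{-N+1},x)\ge v_*N-o(N).
\]
So, on a full-probability event not involving $f$, the sequence $(h_{f,-N})$ has type $\theta_*$ whenever $\limsup_kf(k)/k\le\theta_*$. Lemma \ref{lem:type} gives $\limsup_N\nabla h_{f,-N}(x)\le\nabla W^{\theta_j}(x)$ for every $j$. In the other direction, Lemmas \ref{lem:mono}(ii) and \ref{lem:min} give
\[
\nabla h_{f,-N}(x)\ge G(d_{-N+1},x+e_1)-G(d_{-N+1},x)\longrightarrow\nabla W^*(x).
\]
Letting $j\to\infty$ completes the proof.
\end{proof}

\subsection{The solvable cases}\label{sec:cor}
\begin{proof}[Proof of Corollary \ref{cor:solvable}]
All three models satisfy Assumption \ref{ass}. Their full-space shape functions are \cite{Joh,Sep}
\[
g(z)=\inf_{|\kappa|<\alpha}\bigl[z_1M(\alpha+\kappa)+z_2M(\alpha-\kappa)\bigr].
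\]
The function $M$ is smooth, strictly convex and strictly decreasing, with $M(0+)=\infty$. So $g$ is differentiable, $\Theta=(\theta_*,\infty)$, $g(1,1)=2M(\alpha)$, and
\[
V(M(\alpha+\kappa))=M(\alpha+\kappa)+M(\alpha-\kappa)\qquad\text{for }-\alpha<\kappa\le0.
\]
In particular, $\theta_*\ge M(\alpha)$ by Lemma \ref{lem:convex}(iii).

By \eqref{eq:BC} and the law of large numbers, $\nu_{u,\kappa}$ has slope $M(\alpha+\kappa)$ if $\kappa<u$, and $\nu_{u,u}$ has slope $M(\alpha-u)$. An invariant measure with a slope at most $\theta_*$ must be $\mu_*$, since it is a mixture of extremal measures and can charge no $\mu_\theta$ with $\theta\in\Theta$. The slope of $\nu_{u,u\wedge0}$ is at most $M(\alpha)$. Hence $\nu_{u,u\wedge0}=\mu_*$.

If $u\le0$, Theorem \ref{thm:main}(iii) now gives $v_*=M(\alpha-u)+M(\alpha+u)=V(M(\alpha+u))$. As $V$ is strictly increasing on $[M(\alpha),\infty)$, we get $\theta_*=M(\alpha+u)$. If $u>0$ and $\theta_*>M(\alpha)$, then some $\nu_{u,\kappa}$ with $\kappa<0$ would have slope in $(M(\alpha),\theta_*]$. It would then equal $\mu_*=\nu_{u,0}$, whose slope is $M(\alpha)$, which is absurd. So $\theta_*=M(\alpha+u\wedge0)$ in all cases.

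By Theorem \ref{thm:main}(i), $\nu_{u,\kappa}=\mu_{M(\alpha+\kappa)}$ for $-\alpha<\kappa<u\wedge0$, and these slopes exhaust $\Theta$. This proves the classification. Finally, for $f$ independent of the weights, the profile of $h_{f,0}$ on row $n$ has the law of the profile of $h_{f,-n}$ on row $0$. The convergence statements therefore follow from Theorem \ref{thm:1F1S}.
\end{proof}

\end{document}
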